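\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{MainTheorem}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\On}{\mathrm{O}(n)}
\newcommand{\ed}{\mathrm{d}}

\title{Positivity conditions on the curvature of Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
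\thanks{{\it Mathematics subject classification}: 53C21, 53C23, 58D17}

\begin{document}

\begin{abstract}
We determine which scale invariant positivity conditions on the Riemann tensor, convex or not, restrict the topology of a manifold. They are exactly those which imply positive scalar curvature. Every other condition is satisfied, on every manifold, by a $C^1$-dense and weakly contractible set of metrics. A condition on the Ricci tensor can always be replaced by its convex hull.
\end{abstract}

\maketitle

\section{Introduction}

By theorems of Schoen-Yau \cite{schoen_yau} and Gromov-Lawson \cite{gromov_lawson}, a torus admits no metric of positive scalar curvature. Lower bounds on the scalar curvature even persist under uniform limits of metrics, as shown by Gromov \cite{gromov_billiards} and, with another proof, by Bamler \cite{bamler}. The opposite sign behaves differently. Aubin \cite{aubin} found metrics of negative scalar curvature on all closed manifolds of dimension at least three. Lohkamp \cite{lohkamp95} proved that such metrics are $C^0$-dense, and that negative Ricci curvature is unobstructed as well \cite{lohkamp94}.

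The problem of locating the border between rigid and flexible curvature conditions runs through Gromov's work \cite{gromov_pdr, gromov_sign, gromov_dozen, gromov_four}. On the positive side, scalar curvature is usually regarded as the weakest rigid condition. Among convex conditions this is elementary: averaging over the orthogonal group shows that each non-trivial one implies positive scalar curvature. For non-convex conditions, averaging gives no information. One may ask, for example, that all eigenvalues of the Ricci tensor but one be positive. This is not implied by positive scalar curvature and does not imply it. Can a condition of this kind obstruct the topology of a manifold? We show that it cannot, for all conditions on the full curvature tensor and in all dimensions.

To state the result, we have to say what a positivity condition is. Throughout, $n \geq 3$ and manifolds are smooth and without boundary. Let $\cR$ be the space of algebraic curvature tensors on $\R^n$, with the convention that $R(x,y,x,y)$ is the sectional curvature of an orthonormal pair $x,y$. For covectors $\xi,\eta$ we set
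\[
(\xi \wedge \eta)^2:=(\xi \wedge \eta) \otimes (\xi \wedge \eta) \in \cR.
\]
If $\xi,\eta$ are orthonormal, this is the curvature tensor of $S^2 \times \R^{n-2}$. Let $P \subset \cR$ be the convex cone generated by these tensors (compare \cite{petrunin}). Its elements have non-negative curvature operator. The curvature tensor $I=\sum_{i<j}(e_i \wedge e_j)^2$ of the unit sphere belongs to $P$. By a cone we mean a set which is stable under multiplication by positive numbers. It need not be convex.

\begin{Definition} \label{def_positivity}
A positivity condition is a non-empty, open, $\On$-invariant cone $Q \subset \cR$ such that $Q+P \subset Q$. It is a Ricci condition if membership in $Q$ only depends on the Ricci tensor.
\end{Definition}

Thus we only require that the condition be independent of frame and scale, and that it be kept when curvature is added. The last axiom is modelled on the Dirichlet sets of Harvey-Lawson \cite{harvey_lawson}. Any strict homogeneous inequality which is continuous and monotone in the sectional curvatures, or in the eigenvalues of the Ricci tensor or of the curvature operator, gives an example.

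Let $\Met(M)$ be the space of smooth metrics on an $n$-manifold $M$, with the topology of $C^\infty$-convergence on compact sets. A $Q$-metric is a metric whose curvature tensor, written in an orthonormal frame, lies in $Q$ at each point. The $Q$-metrics form a subspace $\Met_Q(M)$. The term $C^1$-dense refers to the fine $C^1$-topology, in which the allowed error is an arbitrary positive continuous function on $M$.

\begin{MainTheorem} \label{mainthm_dichotomy}
For a positivity condition $Q \subset \cR$, the following are equivalent.
\begin{enumerate}
\item $Q$ is not contained in $\{\scal>0\}$.
\item The torus $T^n$ has a $Q$-metric.
\item Every $n$-manifold has a complete $Q$-metric.
\item For every $n$-manifold $M$, the space $\Met_Q(M)$ is weakly contractible and $C^1$-dense in $\Met(M)$.
\end{enumerate}
\end{MainTheorem}

The second theorem concerns the rigid side of this alternative.

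\begin{MainTheorem} \label{mainthm_convex}
Let $Q$ be a positivity condition. Suppose that $Q$ is a Ricci condition, or that $\conv Q=\{\scal>0\}$. Then for every $n$-manifold $M$ the inclusion
\[
\Met_Q(M) \hookrightarrow \Met_{\conv Q}(M)
\]
is a weak homotopy equivalence with $C^1$-dense image.
\end{MainTheorem}

In dimension three, every positivity condition is a Ricci condition, so that Theorem \ref{mainthm_convex} applies to all of them.

Here are some concrete cases. Put $N:=\binom n2$. Let $\lambda_1 \leq \dots \leq \lambda_n$ and $\mu_1 \leq \dots \leq \mu_N$ be the eigenvalues of the Ricci tensor and of the curvature operator. Let $K_{\min},K_{\max}$ be the extreme sectional curvatures at a point.

\begin{Corollary} \label{cor_eigenvalues}
Consider one of the inequalities
\begin{gather*}
\lambda_1+(n-1+\epsilon)\lambda_2>0, \qquad \mu_1+(N-1+\epsilon)\mu_2>0,\\
K_{\max}+(N-1-\epsilon)K_{\min}>0.
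\end{gather*}
If $0<\epsilon \leq 1$, it is satisfied by a complete metric on every $n$-manifold. If $\epsilon=0$, the metrics satisfying it have positive scalar curvature, and their inclusion into the space of all metrics of positive scalar curvature is a weak homotopy equivalence.
\end{Corollary}

In particular, every manifold has a metric whose curvature operator has at most one non-positive eigenvalue at each point. In contrast, a closed manifold with $\mu_1+\mu_2>0$ is diffeomorphic to a spherical space form, by B\"ohm-Wilking \cite{boehm_wilking}.

For conditions weaker than positive scalar curvature, no monotonicity is needed.

\begin{Corollary} \label{cor_maximal}
Let $\Omega \subset \cR$ be a connected, open, $\On$-invariant cone which properly contains $\{\scal>0\}$. Then $\Omega$-metrics are $C^1$-dense on every $n$-manifold.
\end{Corollary}

The proofs reduce both theorems to a question on the principal symbol of the map $g \mapsto \Rm(g)$. Convex integration allows us to assume that $Q$ is convex in the directions of the image of this symbol. The main point is that a cone with this partial convexity is either the whole space or lies in a half-space. Invariant theory then identifies the half-space.

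We add some comments on the hypotheses and on the scope of the results.
\begin{enumerate}
\item The analogue of Theorem \ref{mainthm_dichotomy} for Hessians of functions is false. The symmetric matrices with a positive eigenvalue form an open, invariant, monotone cone which lies in no half-space, but no function on a torus has its Hessian in this cone everywhere. The difference is that the symbols of the Hessian have one-dimensional images, which do not intersect each other. For the curvature tensor they intersect, and Lemma \ref{lemma_hyperplane} exploits this.

\item The monotonicity axiom cannot be dropped from Theorem \ref{mainthm_dichotomy}, as negative sectional curvature shows. It can be reversed. If $Q-P \subset Q$, the same proofs, with the signs changed in Lemma \ref{lemma_loops}, give (3) and (4) whenever $Q$ is not contained in $\{\scal<0\}$.

\item In the flexible case, the metrics with $\Rm-cI \in Q$ are also $C^1$-dense, for each $c \in \R$. This follows by applying Proposition \ref{prop_hprinciple} to $Q+cI$. We do not classify arbitrary conditions without scale invariance.

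\item If $n \geq 4$ and $Q$ is a general positivity condition inside $\{\scal>0\}$, we can replace $Q$ by the hull $\widehat Q$ of Section \ref{sec_symbols}. We do not claim that it can always be replaced by $\conv Q$.
\end{enumerate}

Let us describe the relation to earlier work. On open manifolds, and without completeness, open curvature conditions are governed by Gromov's $h$-principle for invariant relations \cite{gromov_pdr}. This does not apply to closed manifolds. General curvature conditions have been studied in connection with surgery \cite{hoelzel} and with boundaries \cite{frerichs}. Existence results on all closed manifolds are known for particular inequalities on the negative side, such as those of Aubin and Lohkamp and Catino's inequality $\scal+t|W|<0$ \cite{catino}. Convex integration was applied to the scalar curvature in \cite{nardmann, aliouane_rifford_theilliere, wan}. We have not found the question above stated in print for the precise class of Definition \ref{def_positivity}, and we know of no earlier answer to it.

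Our analytic tool is Gromov's convex integration \cite[Section 2.4]{gromov_pdr}, in the form of iterated convex hull extensions \cite{spring}. We include the proof, which monotonicity makes short. As in Perelman's gluing construction \cite{perelman}, transitions are absorbed by large positive curvature in thin layers. The algebraic part is a version for sets of a theorem of Kirchheim-Kristensen \cite{kirchheim_kristensen} on homogeneous directionally convex functions, and the idea of enlarging the space of translational symmetries step by step comes from their proof. Their theorem does not apply here, since only the slices of a set are convex. Indeed, it holds for Hessians, while our statement does not.

\subsection{Plan of the paper}
In Section \ref{sec_symbols} we define the hull $\widehat Q$ and deduce the two theorems from two propositions. The first of these, an $h$-principle, is proved in Section \ref{sec_convex_integration}. The second one computes $\widehat Q$. Its proof occupies Section \ref{sec_separation} and, for Ricci conditions, Section \ref{sec_diagonal}. The corollaries are proved in Section \ref{sec_examples}.

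\section{Principal symbols}
\label{sec_symbols}

We use two standard facts from linear algebra \cite[Chapter 1]{besse}. A curvature tensor is determined by its sectional curvatures. Dually, the tensors $(\xi \wedge \eta)^2$ span $\cR$, so that $P$ has non-empty interior. Secondly, by the first fundamental theorem of invariant theory for $\On$, every invariant linear functional on $\cR$ is a multiple of $\scal$.

In local coordinates, the covariant curvature tensor of a metric $g$ is
\begin{equation} \label{eq_curvature}
\Rm(g)_{ijkl}=\tfrac12\left(\partial_j\partial_k g_{il}+\partial_i\partial_l g_{jk}-\partial_i\partial_k g_{jl}-\partial_j\partial_l g_{ik}\right)+F_{ijkl}(g,\partial g),
\end{equation}
with smooth functions $F_{ijkl}$. Up to the factor $-\frac12$, the principal symbol at a covector $\xi \neq 0$ is the linear map
\[
\sigma_\xi:\Sym^2(\R^n)^* \to \cR, \qquad \sigma_\xi(h)_{ijkl}=\xi_i\xi_kh_{jl}+\xi_j\xi_lh_{ik}-\xi_j\xi_kh_{il}-\xi_i\xi_lh_{jk}.
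\]
We denote its image by $W_\xi$. The union of these spaces is the wave cone in the sense of Tartar \cite{tartar}. Since $\sigma_\xi(\eta \otimes \eta)=(\xi \wedge \eta)^2$, we have
\begin{equation} \label{eq_symbol_properties}
(\xi \wedge \eta)^2 \in W_\xi \cap W_\eta, \qquad \sigma_\xi(h) \in P \ \text{ if } h \geq 0.
\end{equation}
Note that $\cR$, $P$ and $\sigma_\xi$ make sense on any vector space, without a scalar product.

A set $A \subset \cR$ is called \emph{monotone} if $A+P \subset A$. It is called \emph{wave convex} if all slices $A \cap (R+W_\xi)$ are convex. For any $A$, let $c_\xi(A)$ be the set of all $R$ which lie in the convex hull of $A \cap (R+W_\xi)$. Equivalently, $R \in c_\xi(A)$ if there are finitely many symmetric forms $h_i$ and numbers $t_i>0$ with
\begin{equation} \label{eq_splitting}
\sum_i t_i=1, \qquad \sum_i t_ih_i=0, \qquad R+\sigma_\xi(h_i) \in A.
\end{equation}
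The second equation is achieved by subtracting from each $h_i$ the mean $\sum_j t_jh_j$, which lies in $\ker \sigma_\xi$. We define
\[
\widehat A:=\bigcup c_{\xi_r} \cdots c_{\xi_1}(A),
\]
where the union runs over all finite sequences of non-zero covectors.

\begin{Lemma} \label{lemma_hull}
The set $\widehat A$ is wave convex and $A \subset \widehat A \subset \conv A$. If $A$ is open, monotone, $\On$-invariant, a cone, or invariant under some translation, then so is $\widehat A$.
\end{Lemma}

\begin{proof}
The operation $c_\xi$ preserves inclusions and satisfies $A \subset c_\xi(A) \subset \conv A$. It commutes with translations and dilations, and $k\,c_\xi(A)=c_{k\xi}(kA)$ for $k \in \On$. By \eqref{eq_splitting} it preserves openness. This gives everything but wave convexity. Two points of $\widehat A$ lie in a common set $c_{\xi_r} \cdots c_{\xi_1}(A)$, as one sees by concatenating their sequences. If they differ by an element of $W_\xi$, the segment between them lies in $c_\xi c_{\xi_r} \cdots c_{\xi_1}(A)$.
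\end{proof}

\begin{Proposition} \label{prop_hprinciple}
Let $Q \subset \cR$ be open, monotone and $\On$-invariant. For every $n$-manifold $M$, the inclusion $\Met_Q(M) \hookrightarrow \Met_{\widehat Q}(M)$ is a weak homotopy equivalence with $C^1$-dense image.
\end{Proposition}

\begin{Proposition} \label{prop_hull}
Let $Q$ be a positivity condition.
\begin{enumerate}
\item If $Q$ is not contained in $\{\scal>0\}$, then $\widehat Q=\cR$.
\item If $\conv Q=\{\scal>0\}$, then $\widehat Q=\conv Q$.
\item If $Q$ is a Ricci condition, then $\widehat Q=\conv Q$.
\end{enumerate}
\end{Proposition}

The next three sections prove these propositions. We first draw the consequences.

\begin{proof}[Proof of Theorems \ref{mainthm_dichotomy} and \ref{mainthm_convex}]
Assume statement (1) of Theorem \ref{mainthm_dichotomy}. Then $\Met_{\widehat Q}(M)=\Met(M)$ by Proposition \ref{prop_hull}. This space is convex, so Proposition \ref{prop_hprinciple} gives (4). Every manifold has a complete metric $g$, and each metric $g' \geq \frac12 g$ is complete. Hence (4) implies (3), which contains (2). Finally, (2) implies (1) because $T^n$ has no metric of positive scalar curvature \cite{gromov_lawson}.

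Theorem \ref{mainthm_convex} is the combination of Proposition \ref{prop_hprinciple} with parts (2) and (3) of Proposition \ref{prop_hull}.
\end{proof}

\section{Convex integration}
\label{sec_convex_integration}

Fix a closed disc $D$ of dimension $k \geq 0$ and put $X:=D \times M$. Points of $X$ are written $p=(\kappa,x)$. A \emph{family} is a continuous map $g:D \to \Met(M)$. We write $g(p)$ and $\Rm(g)(p)$ for the values of $g_\kappa$ and $\Rm(g_\kappa)$ at $x$. Derivatives and $C^1$-norms always refer to the variable $x$.

Consider the bundle of triples $(p,\gamma,R)$, where $\gamma$ is a scalar product and $R$ is an algebraic curvature tensor on $T_xM$. A \emph{relation} is an open subset $\cA$ of this bundle whose fibers
\[
\cA_{p,\gamma}:=\{R:(p,\gamma,R) \in \cA\}
\]
are monotone. A family $g$ satisfies $\cA$ at $p$ if $\Rm(g)(p) \in \cA_{p,g(p)}$. The sets $Q$ and $\widehat Q$ from Proposition \ref{prop_hprinciple} define relations $\cQ$ and $\widehat\cQ$ by means of $\gamma$-orthonormal frames.

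A \emph{patch} $(U,u)$ consists of an open set $U \subset X$ and a smooth function $u$ without critical points on the projection of $U$ to $M$. Given a relation $\cA$, we define $\cA^{U,u}$ by
\[
\cA^{U,u}_{p,\gamma}:=\begin{cases} c_{\ed u(x)}(\cA_{p,\gamma}) & \text{ if } p \in U,\\ \cA_{p,\gamma} & \text{ if } p \notin U. \end{cases}
\]
This is again a relation: it is open, because the forms $h_i$ in \eqref{eq_splitting} can be extended to nearby points as constants in a chart. It contains $\cA$, and it increases with $\cA$.

In the next two lemmas, $g$ is a family which satisfies $\cA^{U,u}$ everywhere. We let $B \subset U$ be the set of points where $g$ does not satisfy $\cA$, and we assume that $B$ is compact. We set $\xi:=\ed u$.

\begin{Lemma} \label{lemma_loops}
There are symmetric forms $h(p,\theta)$ on $T_xM$, depending smoothly on $(p,\theta) \in U \times \R/\Z$ and vanishing for $p$ outside a compact subset of $U$, such that
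\[
\int_0^1 h(p,\theta)\,\ed\theta=0, \qquad \Rm(g)(p)+\sigma_\xi(h(p,\theta)) \in \cA_{p,g(p)}.
\]
\end{Lemma}

\begin{proof}
For $p \in U$, let $S_p$ be the set of symmetric forms $h$ with $\Rm(g)(p)+\sigma_\xi(h) \in \cA_{p,g(p)}$. The union $S$ of the $S_p$ is open. By \eqref{eq_symbol_properties}, if $h \in S_p$ and $h' \geq h$, then $h' \in S_p$.

By \eqref{eq_splitting}, each point of $B$ has a relatively compact neighborhood in $U$ on which the zero section is a convex combination of smooth sections of $S$, with constant coefficients. On $U \setminus B$, the zero section itself lies in $S$. Take finitely many such neighborhoods covering $B$, add $U \setminus B$, and multiply the coefficients by a subordinate partition of unity. We obtain smooth functions $w_1,\dots,w_m \geq 0$ on $U$, and smooth sections $h_j$ of $S$ defined near $\spt w_j$, with
\[
\sum_j w_j=1, \qquad \sum_j w_jh_j=0.
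\]
Here $h_1=0$ belongs to $U \setminus B$, and $w_2,\dots,w_m$ have compact support.

Choose a smooth compactly supported $\varphi:U \to [0,1]$ which equals $1$ on the supports of $w_2,\dots,w_m$, and a metric $\gamma_0$ on $M$. By compactness there are $\epsilon,\Lambda>0$ such that
\begin{equation} \label{eq_room}
h_j(p)-\epsilon\gamma_0 \in S_p, \qquad -\tfrac12\Lambda\gamma_0 \leq h_j(p) \leq \tfrac12\Lambda\gamma_0 \qquad \text{for } p \in \spt w_j \cap \spt\varphi.
\end{equation}

Fix $0<\delta<\frac14$ with $4m\delta\Lambda<\epsilon$. Let $\rho \geq 0$ be a smooth function on $\R/\Z$ with integral $1$ and support in $[-\delta,\delta]$. Let $b:\R/\Z \to [0,1]$ be smooth, equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$. With $a_0:=0$ and $a_j:=w_1+\dots+w_j$, define
\[
\chi_j(p,\theta):=\int_{a_{j-1}(p)}^{a_j(p)}\rho(\theta-\theta')\,\ed\theta', \qquad \beta(p,\theta):=\sum_{j=1}^m b(\theta-a_j(p)).
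\]
The $\chi_j$ are smooth and non-negative, their sum is $1$, and the mean of $\chi_j$ over $\theta$ is $w_j$. In particular $\chi_j$ vanishes where $w_j$ does. The mean $\bar\beta$ of $\beta$ is a constant, and $\bar\beta \leq 4m\delta$. We set
\[
h:=\sum_j\chi_jh_j+\Lambda\varphi\,(\beta-\bar\beta)\gamma_0.
\]
This is smooth and has mean zero. If $p \notin \spt\varphi$, then $w_1(p)=1$ and $h(p,\theta)=0 \in S_p$.

Let $p \in \spt\varphi$ and $\theta \in \R/\Z$. We claim that
\[
\sum_i\chi_ih_i+\Lambda\varphi\beta\gamma_0 \geq h_j \quad \text{at } (p,\theta)
\]
for some $j$ with $w_j(p)>0$. This is clear if some $\chi_j(p,\theta)$ equals $1$. Otherwise at least two of the $\chi_j(p,\theta)$ are positive. Then $\theta$ is within $\delta$ of one of the $a_j(p)$, so that $\beta(p,\theta) \geq 1$. Moreover $w_j(p)>0$ for some $j \geq 2$, so that $\varphi(p)=1$. By \eqref{eq_room} the left hand side is at least $\frac12\Lambda\gamma_0 \geq h_j$, which proves the claim.

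It follows that $h(p,\theta) \geq h_j(p)-\epsilon\gamma_0$, hence $h(p,\theta) \in S_p$.
\end{proof}

\begin{Lemma} \label{lemma_corrugation}
There are smooth families $f$ of symmetric $2$-tensors, supported in a fixed compact subset of $U$ and arbitrarily small in $C^1$, such that $g+f$ satisfies $\cA$ everywhere and $g+sf$ satisfies $\cA^{U,u}$ everywhere for all $s \in [0,1]$.
\end{Lemma}

\begin{proof}
Let $h$ be as in Lemma \ref{lemma_loops}, vanishing outside the compact set $Y \subset U$. Let $H(p,\theta)$ be the periodic solution of $\partial_\theta^2H=h$ with mean zero. For large $\nu$, put
\[
f(p):=-2\nu^{-2}H(p,\nu u(x)),
\]
extended by zero outside $Y$. Then $f$ and its first derivatives are $O(\nu^{-1})$, and
\[
\partial_i\partial_kf_{jl}=-2\xi_i\xi_k\,h_{jl}(p,\nu u(x))+O(\nu^{-1}).
\]
By \eqref{eq_curvature} we have, uniformly in $p \in Y$ and $s \in [0,1]$,
\[
\Rm(g+sf)(p)=\Rm(g)(p)+s\,\sigma_\xi\big(h(p,\nu u(x))\big)+O(\nu^{-1}).
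\]
Consider the triples
\[
\big(p,\,g(p),\,\Rm(g)(p)+s\,\sigma_\xi(h(p,\theta))\big), \qquad p \in Y,\ \theta \in \R/\Z.
\]
For $s=1$ they form a compact subset of $\cA$. For $s=0$ they lie in $\cA^{U,u}$. Since the $W_\xi$-slices of $\cA^{U,u}$ over $U$ are convex, for $s \in [0,1]$ they form a compact subset of $\cA^{U,u}$. Both relations are open, so the assertions hold on $Y$ for large $\nu$. Outside $Y$ we have $f=0$, and $g$ satisfies $\cA$ there, by Lemma \ref{lemma_loops} on $U \setminus Y$ and by assumption on $X \setminus U$.
\end{proof}

\begin{Lemma} \label{lemma_compact}
Let $g$ be a family which satisfies $\widehat\cQ$ on $X$ and $\cQ$ on a closed set $Z \subset X$. Let $C \subset X$ be compact. Then $g$ is homotopic, through families satisfying $\widehat\cQ$, to a family which satisfies $\cQ$ on $C \cup Z$. The homotopy is constant on $Z$ and outside a compact set, and can be chosen arbitrarily small in $C^1$.
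\end{Lemma}

\begin{proof}
Let $\cA_0$ be the relation which equals $\cQ$ over $C$ and $\widehat\cQ$ over $X \setminus C$. It is open, being the union of $\cQ$ and of the part of $\widehat\cQ$ over an open set. The set $B_0 \subset C$ where $g$ does not satisfy $\cA_0$ is compact and disjoint from $Z$.

Let $p=(\kappa,x) \in B_0$. There are covectors $\xi_1,\dots,\xi_r$ at $x$ with
\[
\Rm(g)(p) \in c_{\xi_r} \cdots c_{\xi_1}(\cQ_{p,g(p)}).
\]
Choose patches $(U,u_1),\dots,(U,u_r)$ with $p \in U \subset X \setminus Z$ and $\ed u_i(x)=\xi_i$. The relation obtained from $\cQ$ by applying these patches in turn is open, so $g$ satisfies it in a neighborhood of $p$. Cover $B_0$ by finitely many such neighborhoods and concatenate the lists of patches. We get patches $(U_1,u_1),\dots,(U_l,u_l)$, disjoint from $Z$, and relations
\[
\cA_j:=\cA_{j-1}^{U_j,u_j}, \qquad j=1,\dots,l,
\]
such that $g$ satisfies $\cA_l$ everywhere. Since $\widehat Q$ is wave convex, all $\cA_j$ are contained in $\widehat\cQ$.

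Suppose that a family satisfies $\cA_j$ everywhere. It then satisfies $\widehat\cQ$, hence $\cA_{j-1}$ outside $C$. The set where it fails to satisfy $\cA_{j-1}$ is therefore compact, and Lemma \ref{lemma_corrugation} deforms it within $\cA_j$ to a family satisfying $\cA_{j-1}$. Doing this for $j=l,\dots,1$, we arrive at a family which satisfies $\cA_0$ and coincides with $g$ near $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_hprinciple}]
Let $g:D \to \Met_{\widehat Q}(M)$ map $\partial D$ into $\Met_Q(M)$. It is enough to deform $g$ within $\Met_{\widehat Q}(M)$, relative to $\partial D$, into $\Met_Q(M)$, with a $C^1$-error less than a given positive continuous function $\epsilon$ on $M$. The case where $D$ is a point gives the density.

Choose compact sets $\emptyset=M_0 \subset M_1 \subset \cdots$ whose interiors cover $M$. Apply Lemma \ref{lemma_compact} successively for $i=1,2,\dots$ with
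\[
C=D \times M_i, \qquad Z=(\partial D \times M) \cup (D \times M_{i-1}),
\]
and with an error less than $2^{-i}\epsilon$. Run the $i$-th homotopy during the time interval $[1-2^{1-i},1-2^{-i}]$. On each compact subset of $M$, the resulting homotopy is constant for times close to $1$. It therefore extends continuously to time $1$, where it takes values in $\Met_Q(M)$.
\end{proof}

\section{Separation of wave convex cones}
\label{sec_separation}

We call $A \subset \cR$ \emph{admissible} if it is a non-empty, open, monotone, wave convex cone. No invariance under $\On$ is required. An admissible cone containing $0$ equals $\cR$, and we call all others \emph{proper}. The set
\[
L(A):=\{w \in \cR:A+\R w=A\}
\]
is a linear subspace. If $A$ is proper, then $A \cap L(A)=\emptyset$. For each $\xi$, the set $A_\xi:=A \cap W_\xi$ is an open convex cone in $W_\xi$, possibly empty. Its boundary $\partial A_\xi$ is always taken in $W_\xi$.

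\begin{Lemma} \label{lemma_recession}
Let $A$ be admissible and let $w$ be in the closure of $A_\xi$. Then $A+tw \subset A$ for all $t \geq 0$.
\end{Lemma}

\begin{proof}
We may assume $t=1$. Let $R \in A$ and suppose first that $w \in A_\xi$. For large $s>1$ we have $R+sw=s(w+s^{-1}R) \in A$. Wave convexity gives $R+w \in A$. In general, choose $w' \in A_\xi$ so close to $w$ that $R+w-w' \in A$, and apply the first case to $w'$.
\end{proof}

\begin{Lemma} \label{lemma_enlarge}
Let $A$ be a proper admissible cone.
\begin{enumerate}
\item If $A_\xi=\emptyset$, then $A+W_\xi$ is a proper admissible cone.
\item If $w \in \partial A_\xi$, then $A+\R w$ is a proper admissible cone.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $v \in \cR$ satisfies $A+tv \subset A$ for all $t \geq 0$. Then $A+\R v$ is the increasing union of the translates $A-sv$ as $s \to \infty$, hence wave convex. It is also an open monotone cone, so it is admissible.

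(1) Let $v:=\sigma_\xi(h_0)$ with $h_0$ positive definite. By \eqref{eq_symbol_properties} we have $v \in P$, and each $w \in W_\xi$ satisfies $w+sv \in P$ for large $s$. Thus $A+w \subset A-sv$, and $A+W_\xi=A+\R v$ is admissible. It does not contain $0$, because $A_\xi=\emptyset$.

(2) By Lemma \ref{lemma_recession}, $A+\R w$ is admissible. If it contains $0$, then $tw \in A$ for some $t \in \R$. The case $t>0$ is impossible, since $w$ is a boundary point of the open cone $A_\xi$. If $t \leq 0$, then Lemma \ref{lemma_recession} gives $0=tw+|t|w \in A$, which is also impossible.
\end{proof}

The next lemma is the place where the particular form of the symbol matters.

\begin{Lemma} \label{lemma_hyperplane}
Let $L \subset \cR$ be a subspace such that $L \cap W_\xi$ has codimension at most one in $W_\xi$ for each $\xi \neq 0$. Then $L$ has codimension at most one in $\cR$.
\end{Lemma}

\begin{proof}
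Let $q(\xi,\eta)$ be the class of $(\xi \wedge \eta)^2$ in $\cR/L$. The values of the polynomial map $q$ span $\cR/L$, and we may assume that $q$ is not identically zero. Take four non-zero covectors $\xi,\eta,\xi',\eta'$. By \eqref{eq_symbol_properties}, the vectors $q(\xi,\eta)$ and $q(\xi,\eta')$ lie in the image of $W_\xi$, so they are linearly dependent. Similarly, $q(\xi,\eta')$ and $q(\xi',\eta')$ lie in the image of $W_{\eta'}$ and are linearly dependent.

Hence $q(\xi,\eta)$ and $q(\xi',\eta')$ are linearly dependent whenever $q(\xi,\eta') \neq 0$. The latter holds on a dense set of quadruples. By continuity any two values of $q$ are linearly dependent, so that $\dim \cR/L \leq 1$.
\end{proof}

\begin{Proposition} \label{prop_separation}
For each proper admissible cone $A$ there is a linear functional $\ell$ on $\cR$ which is positive on $A$.
\end{Proposition}

\begin{proof}
Among the proper admissible cones containing $A$, choose one, say $A'$, for which $L:=L(A')$ has maximal dimension. We check the hypothesis of Lemma \ref{lemma_hyperplane}.

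If $A'_\xi=\emptyset$, then Lemma \ref{lemma_enlarge} (1) and the maximality of $\dim L$ give $W_\xi \subset L$. Suppose that $A'_\xi \neq \emptyset$. In the same way, Lemma \ref{lemma_enlarge} (2) gives $\partial A'_\xi \subset L$. Since $A'$ does not meet $L$, the set $A'_\xi$ is a non-empty, open and closed subset of $W_\xi \setminus L$. If $L \cap W_\xi$ had codimension at least two in $W_\xi$, then $W_\xi \setminus L$ would be connected and hence equal to $A'_\xi$. The convex set $A'_\xi$ would then contain two opposite vectors, and therefore $0$. This is a contradiction.

By Lemma \ref{lemma_hyperplane}, and since $L \neq \cR$, the space $L$ is a hyperplane. Thus $A'$ consists of one or both of the open half-spaces bounded by $L$. As $P$ spans $\cR$, there is $v \in P \setminus L$. If $A'$ contained both half-spaces, then $-v \in A'$ and $0=-v+v \in A'$ by monotonicity. So $A'$ is an open half-space.
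\end{proof}

\begin{Corollary} \label{cor_wave_cone}
If $A$ is admissible, then $A \cap W_\xi=(\conv A) \cap W_\xi$ for all $\xi \neq 0$.
\end{Corollary}

\begin{proof}
We may assume that $A$ is proper. If $A_\xi=\emptyset$, apply Proposition \ref{prop_separation} to $A+W_\xi$. The resulting functional vanishes on $W_\xi$ and is positive on $\conv A$, so that both sides are empty.

If $A_\xi \neq \emptyset$ and $w \in \partial A_\xi$, apply Proposition \ref{prop_separation} to $A+\R w$. The resulting functional vanishes at $w$, hence $w \notin \conv A$. Thus $A_\xi$ is a non-empty, open and closed subset of the convex set $(\conv A) \cap W_\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_hull} (1) and (2)]
By Lemma \ref{lemma_hull}, $A:=\widehat Q$ is admissible and $\conv A=\conv Q$.

(1) Suppose that $A \neq \cR$. By Proposition \ref{prop_separation}, some linear functional $\ell$ is positive on $Q$. Since $Q$ is invariant, the average
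\[
\bar\ell(R):=\int_{\On}\ell(kR)\,\ed k
\]
is positive on $Q$ as well. It is invariant, so $\bar\ell=c\cdot\scal$ for some $c \in \R$. If $R \in Q$ and $t$ is large, then $R+tI$ lies in $Q$ and has positive scalar curvature. Hence $c>0$ and $Q \subset \{\scal>0\}$.

(2) By Corollary \ref{cor_wave_cone}, $A_\xi=W_\xi \cap \{\scal>0\}$. The scalar curvature does not vanish identically on $W_\xi$, so the closure of $A_\xi$ contains the hyperplane $W_\xi \cap \ker(\scal)$ of $W_\xi$. By Lemma \ref{lemma_recession}, this hyperplane lies in $L(A)$. By Lemma \ref{lemma_hyperplane}, $L(A)$ has codimension at most one. As $A \subset \{\scal>0\}$, we conclude that $L(A)=\ker(\scal)$ and $A=\{\scal>0\}$.
\end{proof}

\section{Reduction to diagonal tensors}
\label{sec_diagonal}

It remains to treat Ricci conditions. Let $g_0$ be the Euclidean scalar product and
\[
G(R):=\Ric(R)-\tfrac12\scal(R)\,g_0
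\]
the Einstein tensor. Since $n \geq 3$, the map $G$ sends $\cR$ onto the space of symmetric matrices and has the same kernel as $\Ric$.

\begin{Lemma} \label{lemma_einstein}
The space $G(W_\xi)$ consists of all symmetric matrices $T$ with $T\xi=0$.
\end{Lemma}

\begin{proof}
Let $|\xi|=1$ and let $g_\perp:=g_0-\xi \otimes \xi$. The space $W_\xi$ consists of the tensors $\sigma_\xi(h)$ with $h\xi=0$. For such $h$ one computes
\[
\Ric(\sigma_\xi(h))=h+(\tr h)\,\xi \otimes \xi, \qquad G(\sigma_\xi(h))=h-(\tr h)\,g_\perp.
\]
The map $h \mapsto h-(\tr h)g_\perp$ is the identity on trace-free forms and multiplies $g_\perp$ by $2-n \neq 0$. It is therefore an automorphism of the space of symmetric forms on $\xi^\perp$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_hull} (3)]
We have to show that $A:=\widehat Q$ is convex. By Lemma \ref{lemma_hull}, $A=G^{-1}(\Gamma)$ for an $\On$-invariant cone $\Gamma$ of symmetric matrices. It suffices to prove that $a+b \in \Gamma$ for all $a,b \in \Gamma$.

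Suppose first that $a$ and $b$ are diagonal, with first entries $a_1$ and $b_1$.
\begin{enumerate}
\item {\bf Case $a_1b_1>0$.} Put $t:=a_1/b_1$. By Lemma \ref{lemma_einstein}, $a-tb \in G(W_{e_1})$. Since $A$ is wave convex, $\Gamma$ contains the segment from $a$ to $tb$. This segment contains $\frac{t}{1+t}(a+b)$.

\item {\bf Case $a_1b_1 \leq 0$.} There are $\alpha,\beta \geq 0$, not both zero, such that $w:=\alpha a+\beta b$ has first entry $0$. By Lemma \ref{lemma_einstein}, $w=G(\tilde w)$ with $\tilde w \in W_{e_1}$. As $w \in \conv\Gamma$, we have $\tilde w \in \conv A$, and Corollary \ref{cor_wave_cone} gives $\tilde w \in A$. Hence $w \in \Gamma$, and $\Gamma+tw \subset \Gamma$ for $t \geq 0$ by Lemma \ref{lemma_recession}. By symmetry we may assume $\alpha \geq \beta$. Then
\[
a+b=\Big(1-\frac\beta\alpha\Big)b+\frac1\alpha\,w \in \Gamma.
\]
\end{enumerate}
The diagonal matrices in $\Gamma$ thus form a convex cone, which is invariant under permutations of the entries.

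For general $a,b$ we use the classical argument for spectral sets (compare \cite{davis}). After an orthogonal change of basis, $a+b$ is diagonal. The diagonal of $a$ is obtained from the vector of eigenvalues of $a$ by a doubly stochastic matrix. By Birkhoff's theorem it is a convex combination of permutations of this vector, so the diagonal part of $a$ lies in $\Gamma$. The same holds for $b$. The sum of the two diagonal parts is $a+b$, which therefore lies in $\Gamma$.
\end{proof}

This finishes the proofs of Theorems \ref{mainthm_dichotomy} and \ref{mainthm_convex}.

\section{Eigenvalue inequalities and weaker conditions}
\label{sec_examples}

\begin{Lemma} \label{lemma_borderline}
Let $Q \subset \{\scal>0\}$ be a positivity condition. If the scalar flat tensors in the closure of $Q$ span $\ker(\scal)$, then $\conv Q=\{\scal>0\}$.
\end{Lemma}

\begin{proof}
The open convex cone $\conv Q$ is the intersection of the open half-spaces $\{\ell>0\}$ which contain $Q$. Fix such an $\ell$, and let $R$ be a scalar flat tensor in the closure of $Q$. The function $k \mapsto \ell(kR)$ on $\On$ is continuous and non-negative. Its mean is a multiple of $\scal(R)$, hence zero. So $\ell(R)=0$, and $\ell$ is a multiple of $\scal$.
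\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_eigenvalues}]
Each inequality defines a positivity condition $Q_\epsilon$, because its coefficients are non-negative and the elements of $P$ have non-negative Ricci tensor, curvature operator and sectional curvature. The estimates
\begin{gather*}
\scal \geq \lambda_1+(n-1)\lambda_2, \qquad \tfrac12\scal \geq \mu_1+(N-1)\mu_2,\\
\tfrac12\scal \geq K_{\max}+(N-1)K_{\min}
\end{gather*}
show that $Q_0 \subset \{\scal>0\}$. For the last one, sum the sectional curvatures over an orthonormal basis whose first two vectors span a plane of maximal curvature.

For orthonormal $\xi,\eta$, consider in the three cases respectively
\begin{enumerate}
\item the tensors $R$ with $\Ric(R)=g_0-n\,\xi \otimes \xi$, for which $\lambda_1=1-n$ and $\lambda_2=1$;
\item the tensors $I-N(\xi \wedge \eta)^2$, for which $\mu_1=1-N$ and $\mu_2=1$;
\item the tensors $N(\xi \wedge \eta)^2-I$, for which $K_{\max}=N-1$ and $K_{\min}=-1$.
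\end{enumerate}
All of them are scalar flat, and on them the left hand side of the corresponding inequality equals $\epsilon$. For $\epsilon>0$ they lie in $Q_\epsilon$, and Theorem \ref{mainthm_dichotomy} applies.

They also lie in the closure of $Q_0$, as one sees by adding small multiples of $I$. Each of the three families spans $\ker(\scal)$. For the first one, this holds because the forms $g_0-n\,\xi \otimes \xi$ span the trace-free forms and the family is invariant under translation by $\ker(\Ric)$. For the other two, it holds because they are, up to a factor, the projections of the tensors $(\xi \wedge \eta)^2$ to $\ker(\scal)$ along $I$. Now Lemma \ref{lemma_borderline} and Theorem \ref{mainthm_convex} give the statement for $\epsilon=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_maximal}]
Since $\Omega$ is connected and properly contains $\{\scal>0\}$, it contains a scalar flat tensor $R_0$. We use the operator norm on $\cR$. Choose $\delta>0$ such that $\Omega$ contains the closed ball of radius $(N+1)\delta$ around $R_0$, and put
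\[
Q:=\left\{t\,(kR_0-\delta I+v):t>0,\ k \in \On,\ v \in \operatorname{int}P\right\}.
\]
This is a positivity condition, and it contains tensors of negative scalar curvature. By Theorem \ref{mainthm_dichotomy} it is enough to show that $Q \subset \Omega$.

Let $R=kR_0-\delta I+v$. If $\scal(R)>0$, then $R \in \Omega$ by assumption. Otherwise $\scal(v) \leq 2N\delta$. The curvature operator of $v$ is non-negative with trace $\frac12\scal(v)$, so that $\|v\| \leq N\delta$. Hence $\|R-kR_0\| \leq (N+1)\delta$, and again $R \in \Omega$.
\end{proof}

\end{document}
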